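\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[M. Riesz theorem in Bergman spaces]{The sharp M. Riesz conjugate function theorem in Bergman spaces and the Marshall--Smith problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A^p_\alpha$, $\alpha>-1$, be the weighted Bergman space of the upper half-plane. For every $p\ge\alpha+2$ we find the best constant in the inequality
$$\|\Im f\|_{p,\alpha}\le B_{p,\alpha}\|\Re f\|_{p,\alpha},\qquad f\in A^p_\alpha .$$
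This covers the unweighted spaces for all $p\ge2$, and the limit $\alpha\to-1$ gives the constant of Pichorides for all $p>1$. The result is a case of a general theorem, by which power functions are extremal for a large class of homogeneous inequalities in Bergman spaces. The same method solves a problem of Marshall and Smith: if $f$ is holomorphic and integrable in the unit disk and $f(0)=0$, then the preimage of any sector with vertex at the origin carries a share of $\int|f|$ bounded below in terms of the opening alone. It follows that an extremal quasiconformal self-mapping of the disk either is a Teichm\"uller mapping or has a whole circle in the essential range of its dilatation.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\mathbf U$ be the unit disk, $\mathbf H$ the upper half-plane and $dA$ the area measure. For $\alpha>-1$ put
$$d\mu_\alpha=(\Im z)^\alpha\,dA\ \ \text{on }\mathbf H,\qquad d\mu_\alpha=\Big(\log\frac1{|z|}\Big)^\alpha\frac{dA}{|z|^2}\ \ \text{on }\mathbf U .$$
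The two measures correspond to each other locally under $z\mapsto e^{iz}$. For $p>0$ we write $\|F\|_{p,\alpha}=(\int|F|^pd\mu_\alpha)^{1/p}$. On either domain, $A^p(\mu_\alpha)$ is the Bergman space of holomorphic functions with $\|f\|_{p,\alpha}<\infty$. On the disk we also use the measure $dA_\alpha=(1-|z|^2)^\alpha dA$ and its Bergman space $A^p_\alpha(\mathbf U)$. As a set, the space $A^p(\mu_\alpha)$ of the disk is $\{f\in A^p_\alpha(\mathbf U):f(0)=0\}$.

In the Hardy space $H^p$ the best constants in the theorem of M. Riesz are classical. Let $1<p<\infty$, $\bar p=\max\{p,p/(p-1)\}$, and let $f=u+iv\in H^p$ vanish at the origin. Pichorides \cite{pik} proved the sharp inequality
\begin{equation}\label{pico}\|v\|_p\le\cot\frac{\pi}{2\bar p}\,\|u\|_p,\end{equation}
and Verbitsky \cite{ver} (see also Ess\'en \cite{essen}) refined it to
\begin{equation}\label{verb}\sin\frac{\pi}{2\bar p}\,\|f\|_p\le\|u\|_p\le\cos\frac{\pi}{2\bar p}\,\|f\|_p.\end{equation}
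Real linear combinations of $u$ and $v$ were treated by Hollenbeck, Kalton and Verbitsky \cite{studia} (see also \cite{dgz}), and the Riesz projection by Hollenbeck and Verbitsky \cite{verb1}. For harmonic mappings $g+\bar h$ with $g(0)h(0)=0$, Kalaj \cite{tams} obtained the sharp bounds
\begin{equation}\label{kal}\sqrt2\sin\frac{\pi}{2\bar p}\le\frac{\|g+\bar h\|_p}{\|(|g|^2+|h|^2)^{1/2}\|_p}\le\sqrt2\cos\frac{\pi}{2\bar p}.\end{equation}
In \cite{kalaj}, which is our starting point, he found for $1\le p\le2$ the best upper bound when the denominator is formed with $|g|^2+b|h|^2$. Further sharp inequalities of this kind are in \cite{melmar,mel,kg}.

These results are proved by means of subharmonic or plurisubharmonic minorants. Integration over circles or horizontal lines carries them to Bergman spaces with the same constants, as in \cite{tams,melmar}. But a minorant works on each circle separately, so it cannot give anything better than the Hardy space constant. As far as we know, the best constants in the Bergman space versions of \eqref{pico}--\eqref{kal} have not been found for any $p\ne2$.

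Behind this question lies a more general one: how can the mass $|f|^pd\mu_\alpha$ be distributed among the values of $\arg f$? It arose independently in the theory of extremal quasiconformal mappings, in the work of Ortel and Smith \cite{os}. Let
$$\Sigma_\varepsilon=\{w\ne0:|\arg w|<\varepsilon\},\qquad 0<\varepsilon\le\pi .$$
Marshall and Smith \cite{ms} proved that for every $\varepsilon$ there is $\delta>0$ such that
\begin{equation}\label{msi}\int_{f^{-1}(\Sigma_\varepsilon)}|f|\,dA\ge\delta\int_{\mathbf U}|f|\,dA\end{equation}
for all \emph{univalent} $f\in A^1_0(\mathbf U)$ with $f(0)=0$. They asked whether univalence can be dropped. Without it, \eqref{msi} was known only for sufficiently wide sectors. Weighted versions for univalent functions are due to P\'erez-Gonz\'alez and Ramos Fern\'andez \cite{pr}.

We prove a convexity property of the angular distribution of mass, valid for every Bergman function and all $p>0$, $\alpha>-1$. It gives the best constants in the Bergman space versions of \eqref{pico} and \eqref{verb}, and of one side of \eqref{kal}, whenever $p\ge\alpha+2$. It also answers the question of Marshall and Smith affirmatively, and determines the admissible sectors for every $p$ and $\alpha$.

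\section{Main results}
Throughout the paper $\alpha>-1$ and
$$\beta=\alpha+2,\qquad\kappa=\frac p\beta .$$
Let $\nu_\alpha$ be the probability measure on $(-\pi/2,\pi/2)$ proportional to $\cos^\alpha t\,dt$. Put
$$\Phi(c)=\int\Big|\cos\Big(c+\frac t\kappa\Big)\Big|^p d\nu_\alpha(t),\qquad C_{p,\alpha}=\Phi(0)^{1/p},\qquad S_{p,\alpha}=\Phi(\pi/2)^{1/p}.$$
The first two theorems hold both on $\mathbf H$ and on $\mathbf U$.

\begin{theorem}\label{riesz}
Let $p\ge\alpha+2$. Let $m$ be the smaller and $M$ the larger of the numbers $C_{p,\alpha}$, $S_{p,\alpha}$. For $f=u+iv\in A^p(\mu_\alpha)$ we have
\begin{equation}\label{r1}m\|f\|_{p,\alpha}\le\|u\|_{p,\alpha}\le M\|f\|_{p,\alpha},\qquad \|v\|_{p,\alpha}\le\frac Mm\,\|u\|_{p,\alpha},\end{equation}
and, for every real $\eta$,
\begin{equation}\label{r2}\|\Re(e^{i\eta}f)\|_{p,\alpha}\le\max_{c\in\mathbb R}\Big(\frac{\Phi(c+\eta)}{\Phi(c)}\Big)^{1/p}\|u\|_{p,\alpha}.\end{equation}
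For $g,h\in A^p(\mu_\alpha)$ we have
\begin{equation}\label{r3}\|g+\bar h\|_{p,\alpha}\le\sqrt2\,C_{p,\alpha}\,\|(|g|^2+|h|^2)^{1/2}\|_{p,\alpha}\end{equation}
if $p\ge2$, and the opposite inequality if $p\le2$. All the constants are sharp. They are approached, as $\gamma\uparrow1/\kappa$, by constant multiples of
\begin{equation}\label{fg}f_\gamma(z)=\frac{(-iz)^{-\gamma}}{1-iz}\ \ \text{on }\mathbf H,\qquad f_\gamma(z)=\frac{z}{(1-z)^{\gamma}}\ \ \text{on }\mathbf U.\end{equation}
\end{theorem}

Theorem~\ref{riesz} follows from a general principle. Put $\mathcal Lk=k''+p^2k$, so that the Laplacian of $r^pk(\theta)$ is $r^{p-2}\mathcal Lk(\theta)$. The expression $|f|^pk(\arg f)$ is read as $0$ at the zeros of $f$.

\begin{theorem}\label{general}
Let $N$ be a positive integer, $\ell=2\pi/N$ and $p\ge N(\alpha+2)/2$. Let $k$ be a real $\ell$-periodic $C^1$ function with $k'$ absolutely continuous. Assume that for some $a\le b\le a+\ell$
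\begin{equation}\label{arc}\mathcal Lk\le0\ \text{ a.e. on }(a,b),\qquad\mathcal Lk\ge0\ \text{ a.e. on }(b,a+\ell).\end{equation}
Then the inequality
\begin{equation}\label{all}\int|f|^pk(\arg f)\,d\mu_\alpha\ge0\end{equation}
holds for all $f\in A^p(\mu_\alpha)$ if and only if
\begin{equation}\label{test}\int k\Big(c+\frac t\kappa\Big)d\nu_\alpha(t)\ge0\quad\text{for all }c\in\mathbb R.\end{equation}
\end{theorem}

The next theorem has no restriction on $p$ and $\alpha$.

\begin{theorem}\label{mass}
Let $p>0$, $\alpha>-1$ and $0<\varepsilon\le\pi$. There exists $\delta>0$ such that
\begin{equation}\label{sector}\int_{f^{-1}(\Sigma_\varepsilon)}|f|^p\,dA_\alpha\ge\delta\int_{\mathbf U}|f|^p\,dA_\alpha\end{equation}
for all $f\in A^p_\alpha(\mathbf U)$ with $f(0)=0$, if and only if
\begin{equation}\label{thr}\varepsilon>\pi\Big(1-\frac{\alpha+2}{2p}\Big).\end{equation}
Thus every sector is admissible exactly when $\alpha\ge2p-2$. In particular \eqref{msi} holds without univalence, with
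$\delta=\big((\varepsilon-\sin\varepsilon)/(8\pi)\big)^3$.
\end{theorem}

A quasiconformal self-mapping of $\mathbf U$ is \emph{extremal} if its complex dilatation has the least $L^\infty$ norm among the quasiconformal mappings with the same boundary values.

\begin{corollary}\label{qc}
Let $\omega$ be the complex dilatation of an extremal quasiconformal self-mapping of $\mathbf U$, and let $d=\|\omega\|_\infty>0$. Then $\omega=d\,\bar\varphi/|\varphi|$ for some nonzero $\varphi\in A^1_0(\mathbf U)$, or else the essential range of $\omega$ contains the whole circle $\{|w|=d\}$.
\end{corollary}

\begin{remark}\label{rem}
a) For $\alpha=0$ and $p\ge2$ the best constant in $\|v\|_{p,0}\le B_{p,0}\|u\|_{p,0}$ is
$$B_{p,0}=\bigg(\int_0^{\pi/p}\cos^p\theta\,d\theta\bigg/\int_0^{\pi/p}\sin^p\theta\,d\theta\bigg)^{1/p}.$$
For example $B_{4,0}=\big(\frac{3\pi+8}{3\pi-8}\big)^{1/4}\approx1.87$, while $\cot\frac\pi8\approx2.41$. As $p\to\infty$ we have $B_{p,0}\sim p/\pi$, one half of the constant in \eqref{pico}.

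b) As $\alpha\to-1$, the measure $\nu_\alpha$ concentrates at $\pm\pi/2$. Hence $C_{p,\alpha}\to\cos\frac\pi{2p}$ and $S_{p,\alpha}\to\sin\frac\pi{2p}$. Applying \eqref{r1} to polynomials vanishing at $0$, we recover \eqref{pico} and \eqref{verb} for every $p>1$.

c) Some restriction on $p$ is needed in Theorem~\ref{riesz}. For $p=1$ and $\alpha=0$ we have $m=M$, but $f(z)=(1-iz)^{-3}$ on $\mathbf H$ has $\|u\|_{1,0}=3\sqrt3/4$ and $\|v\|_{1,0}=5/4$. We do not determine the best constants for $p<\alpha+2$.

d) Suppose that on the disk $\mu_\alpha$ is replaced by $dA_\alpha$. Then the constants of Theorem~\ref{riesz} are the limits, as $n\to\infty$, of the best constants on $z^nA^p_\alpha(\mathbf U)$. Indeed, $dA_\alpha/d\mu_\alpha\to2^\alpha$ as $|z|\to1$. Since $|f/z^n|^p$ is subharmonic, the share of mass in a fixed smaller disk tends to zero uniformly in $f$, for both measures. Finally, $z^{n-1}f_\gamma$ can replace $f_\gamma$ in the proof of sharpness. We do not determine these constants for fixed $n$.
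\end{remark}

\section{Strategy of the proof}
In place of a subharmonic minorant we use a nonlinear differential inequality for the following measure. Let $\ell=2\pi/N$, where $N$ is a positive integer, and let $\mathbf T_\ell=\mathbb R/\ell\mathbb Z$.

\begin{definition}
The \emph{angular distribution} of $f\in A^p(\mu_\alpha)$ on $\mathbf T_\ell$ is the positive measure $\rho$ given by
$$\int_{\mathbf T_\ell}k\,d\rho=\int|f|^pk(\arg f)\,d\mu_\alpha,\qquad k\in C(\mathbf T_\ell).$$
\end{definition}

\begin{definition}
A continuous real function $q$ on $\mathbb R$ is \emph{$\kappa$-trigonometrically convex} if $q''+\kappa^2q\ge0$ in the sense of distributions.
\end{definition}

If $q$ is such a function and $\theta_1<\theta_2<\theta_3<\theta_1+\pi/\kappa$, then
\begin{equation}\label{three}
q(\theta_2)\sin\kappa(\theta_3-\theta_1)\le q(\theta_1)\sin\kappa(\theta_3-\theta_2)+q(\theta_3)\sin\kappa(\theta_2-\theta_1);
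\end{equation}
see \cite[Lecture 8]{levin}. Indeed, the difference of the two sides is the integral of $q''+\kappa^2q$ against a positive Green's function of $(\theta_1,\theta_3)$. Equality holds for the \emph{sinusoids} $A\cos\kappa(\theta-c)$.

We will write $\beta(\beta-1)\rho=\mathcal L(q^\beta)$, where $q\ge0$ is $\kappa$-trigonometrically convex. The limiting power functions correspond to one positive arch of a sinusoid. The theorems then follow by comparing $q$ with such an arch.

Here is the motivation, which is not needed in the proofs. By Green's formula, integrals of functions of $f$ against $\mu_\alpha$ on $\mathbf H$ can be expressed through the counting function
$$N_\beta(w)=\sum_{f(z)=w}(\Im z)^\beta.$$
Counting functions of this type were used by Shapiro \cite{shapiro} for composition operators and, with $\beta=1$, by Ess\'en, Shea and Stanton \cite{ess} for conjugate functions. The sub-mean value property of $N_\beta$ is well known, but it carries only Hardy space information. The point is that already $N_\beta^{1/\beta}$ should be subharmonic, being locally the $\ell^\beta$ norm of a family of harmonic functions. Our $q^\beta$ is a radial average of $N_\beta$.

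\section{Proofs of the theorems}
All the results rest on the next lemma, which is proved in Section~\ref{lemmasec}.

\begin{lemma}\label{key}
Let $p>0$, $\alpha>-1$, and let $\rho$ be the angular distribution of $f\in A^p(\mu_\alpha)$ on $\mathbf T_\ell$. There is an $\ell$-periodic, $\kappa$-trigonometrically convex function $q\ge0$ such that
\begin{equation}\label{k1}\mathcal L(q^\beta)=\beta(\beta-1)\rho\end{equation}
in the sense of distributions on $\mathbf T_\ell$, and
\begin{equation}\label{k2}d\rho\ge\kappa^2q^\beta\,d\theta.\end{equation}
\end{lemma}

Let $\Gamma(\theta)=\cos^\beta\kappa\theta$ for $|\theta|\le\pi/(2\kappa)$, and $\Gamma(\theta)=0$ elsewhere. Since $\beta>1$, both $\Gamma$ and $\Gamma'$ vanish at $\pm\pi/(2\kappa)$. Between these points $\mathcal L\Gamma=\beta(\beta-1)\kappa^2\cos^\alpha\kappa\theta$. So, if $k\in C^1$ and $k'$ is absolutely continuous, two integrations by parts give
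\begin{equation}\label{parts}
\int_{\mathbb R}\mathcal Lk(\theta)\,\Gamma(\theta-c)\,d\theta=\beta(\beta-1)\kappa\int_{-\pi/2}^{\pi/2}k\Big(c+\frac t\kappa\Big)\cos^\alpha t\,dt.
\end{equation}

\begin{proof}[Proof of inequality of Theorem~\ref{general}]
Assume \eqref{test}. Then the left side of \eqref{parts} is nonnegative for every $c$. Let $q$ be given by Lemma~\ref{key}. From \eqref{k1}, after mollifying $k$, we get
\begin{equation}\label{rep}\beta(\beta-1)\int|f|^pk(\arg f)\,d\mu_\alpha=\int_P\mathcal Lk\;q^\beta\,d\theta\end{equation}
for any interval $P$ of length $\ell$.

If $a=b$, then $\mathcal Lk\ge0$ a.e. and we are done. If $b-a\ge\pi/\kappa$, use \eqref{parts} for those $c$ for which $\Gamma(\cdot-c)$ is supported in $[a,b]$. It shows that $\mathcal Lk=0$ a.e. on $(a,b)$, and again we are done.

So let $0<b-a<\pi/\kappa$, and let $s$ be the sinusoid with $s(a)=q(a)$ and $s(b)=q(b)$. By \eqref{three},
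$$0\le q\le s\quad\text{on }[a,b].$$
If $s\equiv0$, the integrand on the right of \eqref{rep} is nonnegative. Otherwise $s>0$ on $(a,b)$. We can then write $s(\theta)=A\cos\kappa(\theta-c)$, where $A>0$ and the interval
$$W=\Big(c-\frac\pi{2\kappa},\,c+\frac\pi{2\kappa}\Big)$$
contains $(a,b)$. Applying \eqref{three} to the triples $\theta<a<b$ and $a<b<\theta$ with $\theta\in W$, we obtain
$$q\ge s>0\quad\text{on }W\setminus[a,b].$$
The assumption on $p$ says that $\pi/\kappa\le\ell$, so we can choose $P\supset W$. Then $P\subset[b-\ell,a+\ell]$, and $\mathcal Lk\ge0$ a.e. on $P\setminus[a,b]$. Hence
$$\mathcal Lk(\theta)\,\big(q(\theta)^\beta-A^\beta\,\Gamma(\theta-c)\big)\ge0\quad\text{a.e. on }P.$$
Therefore
$$\int_P\mathcal Lk\;q^\beta\,d\theta\ge A^\beta\int_{\mathbb R}\mathcal Lk(\theta)\,\Gamma(\theta-c)\,d\theta\ge0,$$
and \eqref{all} follows from \eqref{rep}.
\end{proof}

\begin{proof}[Proof of sharpness of Theorem~\ref{general}]
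The functions \eqref{fg} belong to $A^p(\mu_\alpha)$ for $1/\kappa-1<\gamma<1/\kappa$. We claim that for every $p>0$ and every continuous $2\pi$-periodic function $k$,
\begin{equation}\label{lim}
\lim_{\gamma\uparrow1/\kappa}\frac{\int|f_\gamma|^pk(\arg f_\gamma)\,d\mu_\alpha}{\int|f_\gamma|^p\,d\mu_\alpha}=\int k\Big(\frac t\kappa\Big)d\nu_\alpha(t).
\end{equation}
Write $-iz=re^{it}$ on $\mathbf H$, and $1-z=re^{it}$ on $\mathbf U$. For small $r$ we have $f_\gamma=r^{-\gamma}e^{-i\gamma t}(1+O(r))$. On $\mathbf H$ the measure is $d\mu_\alpha=r^{\beta-1}\cos^\alpha t\,dr\,dt$. On $\mathbf U$ it is
$$d\mu_\alpha=(1+O(r))\,r^{\beta-1}(\cos t-r/2)^\alpha\,dr\,dt,\qquad\cos t>r/2 .$$
Since $\alpha>-1$, the measures $(\cos t-r/2)^\alpha dt$ on $\{\cos t>r/2\}$ converge weakly to $\cos^\alpha t\,dt$ as $r\to0$. For each $r_0>0$, the contribution of $\{r\ge r_0\}$ to both integrals on the left of \eqref{lim} stays bounded, whereas $\int_0^{r_0}r^{\beta-1-p\gamma}dr\to\infty$. As $\nu_\alpha$ is even, \eqref{lim} follows.

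Now \eqref{all}, applied to $e^{ic}f_\gamma$, gives \eqref{test} in the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{riesz}]
Here $p\ge\beta>1$ and $\kappa\ge1$. We use the identity
$$\mathcal L(|\cos\theta|^p)=p(p-1)|\cos\theta|^{p-2}.$$
By \eqref{parts}, $\Phi(c)$ is a positive multiple of $\int|\cos(c+\theta)|^{p-2}\Gamma(\theta)\,d\theta$. The function $\Gamma$ is even, nonincreasing in $|\theta|$, and supported in $[-\pi/2,\pi/2]$. So $\Phi$ is a positive superposition of the functions
$$c\mapsto\int_{-s}^s|\cos(c+\theta)|^{p-2}d\theta,\qquad0<s\le\pi/2.$$
Their derivatives are $|\cos(c+s)|^{p-2}-|\cos(c-s)|^{p-2}$, and
$$\cos^2(c+s)-\cos^2(c-s)=-\sin2c\,\sin2s\le0\quad\text{for }0\le c\le\pi/2 .$$
Thus on $[0,\pi/2]$ the function $\Phi$ is nonincreasing if $p\ge2$, and nondecreasing if $p\le2$. It is also even and $\pi$-periodic. Hence $m^p\le\Phi\le M^p$, and $C_{p,\alpha}$ equals $M$ for $p\ge2$ and $m$ for $p\le2$.

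Apply Theorem~\ref{general} with $N=2$ to the functions
$$|\cos\theta|^p-m^p,\qquad M^p-|\cos\theta|^p,\qquad B^p|\cos\theta|^p-|\cos(\theta+\eta)|^p,$$
where $B$ is the constant in \eqref{r2}. All three satisfy \eqref{test}, and the first two clearly satisfy \eqref{arc}. For the third,
$$\mathcal Lk=p(p-1)|\cos\theta|^{p-2}\big(B^p-|\cos\eta-\sin\eta\tan\theta|^{p-2}\big).$$
A sublevel set of $|\cos\eta-\sin\eta\tan\theta|$ in $(-\pi/2,\pi/2)$ is an interval, so \eqref{arc} holds here too. We obtain \eqref{r2} and the first part of \eqref{r1}. Applying the latter to $-if$ and to $f$ gives $\|v\|_{p,\alpha}\le M\|f\|_{p,\alpha}\le(M/m)\|u\|_{p,\alpha}$.

We turn to \eqref{r3}. Write $C=C_{p,\alpha}$, and let $\sigma=1$ when $p\ge2$ and $\sigma=-1$ when $p\le2$ (both values are allowed for $p=2$). First we show that
\begin{equation}\label{half}\sigma(2C^p-1)\ge0.\end{equation}
As $\log\cos$ is concave and vanishes at $0$, the quantity $\cos^p(x/p)$ is nondecreasing in $p$ for $p\ge2|x|/\pi$. So $C_{p,\alpha}^p=\int\cos^p(\beta t/p)\,d\nu_\alpha$ is nondecreasing in $p\ge\beta$. If $\beta\le2$, then for $p=2$ the function $\Phi$ is constant, hence equal to $1/2$, and \eqref{half} follows. If $\beta>2$, put $I_s=\int_0^{\pi/2}\cos^st\,dt$. The quantity $sI_s=\int_0^{s\pi/2}\cos^s(x/s)\,dx$ increases with $s$, and $(\beta-1)I_{\beta-2}=\beta I_\beta$. Therefore
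$$2C^p\ge2C_{\beta,\alpha}^\beta=\frac{2I_{2\beta-2}}{I_{\beta-2}}=\frac{(2\beta-2)I_{2\beta-2}}{\beta I_\beta}\ge1 .$$

Let $z,w$ be nonzero complex numbers. Put $\tau=\arg(zw)$ and $x=(|z|^2+|w|^2)/(2|zw|)\ge1$. Then
$$(\sqrt2C)^p(|z|^2+|w|^2)^{p/2}-|z+\bar w|^p=(2|zw|)^{p/2}\psi(x),$$
where $\psi(x)=C^p(2x)^{p/2}-(x+\cos\tau)^{p/2}$. For $x>1$ we have $0<x+\cos\tau\le2x$, so \eqref{half} gives
$$\sigma\psi'(x)=\frac p2\,\sigma\big(2C^p(2x)^{p/2-1}-(x+\cos\tau)^{p/2-1}\big)\ge0 .$$
Hence $\sigma\psi(x)\ge\sigma\psi(1)$. With $k(\tau)=\sigma(C^p-|\cos(\tau/2)|^p)$ this reads
\begin{equation}\label{point}
\sigma\big((\sqrt2C)^p(|z|^2+|w|^2)^{p/2}-|z+\bar w|^p\big)\ge2^p|zw|^{p/2}k(\arg(zw)).
\end{equation}
By continuity \eqref{point} holds also when $zw=0$.

The product $gh$ belongs to $A^{p/2}(\mu_\alpha)$. We apply Theorem~\ref{general} to it, with $N=1$ and with $p/2$ in place of $p$. Condition \eqref{arc} holds because
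$$k''+\frac{p^2}4k=\frac\sigma4\big(p^2C^p-p(p-1)|\cos(\tau/2)|^{p-2}\big).$$
Condition \eqref{test} becomes $\sigma(\Phi(0)-\Phi(c/2))\ge0$, which was proved above. So $\int|gh|^{p/2}k(\arg(gh))\,d\mu_\alpha\ge0$, and integration of \eqref{point} gives \eqref{r3} and its counterpart for $p\le2$.

Finally, by \eqref{lim},
$$\|\Re(e^{ic}f_\gamma)\|^p_{p,\alpha}\big/\|f_\gamma\|^p_{p,\alpha}\to\Phi(c)$$
for every $c$. This proves the sharpness of \eqref{r1} and \eqref{r2}. For \eqref{r3} and its counterpart take $g=h=f_\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mass}]
Condition \eqref{thr} says that $\pi-\varepsilon<\pi/(2\kappa)$. Assume this, and let $f\in A^p_\alpha(\mathbf U)$, $f(0)=0$, $f\not\equiv0$. Apply Lemma~\ref{key} with $\ell=2\pi$, and let $q$ attain its maximum at $c$. Integrating \eqref{k1} over the circle gives
$$\beta(\beta-1)\|f\|_{p,\alpha}^p=p^2\int_0^{2\pi}q^\beta\,d\theta\le2\pi p^2q(c)^\beta .$$
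In \eqref{three} take $\theta_2=c$, replace $q(\theta_1)$ by the larger number $q(c)$, divide by $\sin\kappa(c-\theta_1)$, and let $\theta_1\uparrow c$. Together with the symmetric argument, this gives $q(c+s)\ge q(c)\cos\kappa s$ for $|s|<\pi/\kappa$. Now \eqref{k2} yields
\begin{equation}\label{dens}
d\rho(\theta)\ge\frac{\beta-1}{2\pi\beta}\,\|f\|^p_{p,\alpha}\,\Gamma(\theta-c)\,d\theta,\qquad|\theta-c|<\pi .
\end{equation}
Among the arcs of length $2\varepsilon$, the one centered at $c+\pi$ gives the least integral of the right side. Therefore
\begin{equation}\label{d0}
\int_{f^{-1}(\Sigma_\varepsilon)}|f|^pd\mu_\alpha\ge\delta_0\|f\|^p_{p,\alpha},\qquad\delta_0=\frac{\beta-1}{\pi\beta}\int_{\pi-\varepsilon}^\pi\Gamma(s)\,ds>0.
\end{equation}

It remains to change the measure. With $y=\log(1/|z|)$ we have
$$dA_\alpha=\lambda(y)\,d\mu_\alpha,\qquad\lambda(y)=e^{-2y}\Big(\frac{1-e^{-2y}}y\Big)^\alpha .$$
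The function $\lambda$ is bounded on $(0,\infty)$, and bounded away from zero on each interval $(0,Y]$. Since $|f/z|^p$ is subharmonic, $e^{py}\int_0^{2\pi}|f(e^{ix-y})|^pdx$ is nonincreasing in $y$. Comparing this quantity with its value at $y=Y$, on both sides of $Y$, we get
$$\int_{\{y>Y\}}|f|^pd\mu_\alpha\le T(Y)\|f\|^p_{p,\alpha},\qquad T(Y)=\frac{\int_Y^\infty e^{-py}y^\alpha\,dy}{\int_0^\infty e^{-py}y^\alpha\,dy}.$$
Choose $Y$ with $T(Y)=\delta_0/2$, and remove $\{y>Y\}$ from the integral in \eqref{d0}. We obtain \eqref{sector} with
$$\delta=\frac{\delta_0}2\cdot\frac{\inf_{(0,Y]}\lambda}{\sup_{(0,\infty)}\lambda}.$$
For $p=1$ and $\alpha=0$ we have $\delta_0=(\varepsilon-\sin\varepsilon)/(4\pi)$, $T(Y)=e^{-Y}$ and $\lambda(y)=e^{-2y}$. So $\delta=(\delta_0/2)^3$, as claimed.

Now suppose that $\pi-\varepsilon\ge\pi/(2\kappa)$. By \eqref{lim}, the normalized angular distributions of $-f_\gamma$ converge weakly to a measure without atoms, supported in $|\theta-\pi|\le\pi/(2\kappa)$. This measure vanishes on the closed arc $[-\varepsilon,\varepsilon]$. Hence the share of $|f_\gamma|^pd\mu_\alpha$ on the set $\{-f_\gamma\in\Sigma_\varepsilon\}$ tends to zero. The same is true for $dA_\alpha$, because $\lambda$ is bounded and the mass concentrates at $z=1$, where $\lambda\to2^\alpha$. So \eqref{sector} fails for every $\delta>0$.
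\end{proof}

\begin{proof}[Proof of Corollary~\ref{qc}]
This application motivated the problem in \cite{os,ms}, and the deduction is standard. By the Hamilton--Krushkal theorem \cite{ham}, an extremal dilatation satisfies
$$\sup\Big\{\Re\int_{\mathbf U}\omega\varphi\,dA:\ \varphi\in A^1_0(\mathbf U),\ \int_{\mathbf U}|\varphi|\,dA=1\Big\}=d .$$
Take a maximizing sequence $\varphi_n$ that converges locally uniformly to some $\varphi\in A^1_0(\mathbf U)$. Then
\begin{equation}\label{hk}\int_{\mathbf U}\big(d\,|\varphi_n|-\Re(\omega\varphi_n)\big)dA\to0,\end{equation}
and the integrands are nonnegative. By Fatou's lemma $\omega\varphi=d\,|\varphi|$ a.e. If $\varphi\not\equiv0$, this is the first alternative.

If $\varphi\equiv0$, then $\varphi_n(0)\to0$. So the functions $\psi_n=\varphi_n-\varphi_n(0)$ also satisfy \eqref{hk}, and $\int|\psi_n|\,dA\to1$. Suppose that $de^{-i\theta_0}$ is not in the essential range of $\omega$. Then there are $\varepsilon,\eta>0$ such that, a.e. in $\mathbf U$, we have $\Re(\omega e^{i\theta})\le d-\eta$ whenever $|\theta-\theta_0|<\varepsilon$. Theorem~\ref{mass}, applied to $e^{-i\theta_0}\psi_n$, gives
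$$\int_{\mathbf U}\big(d\,|\psi_n|-\Re(\omega\psi_n)\big)dA\ge\eta\delta\int_{\mathbf U}|\psi_n|\,dA ,$$
which is a contradiction.
\end{proof}

\section{Proof of Lemma~\ref{key}}\label{lemmasec}
We may assume that $f\not\equiv0$. In the case of the disk we replace $f(z)$ by $f(e^{iz})$. Then in both cases $f$ is holomorphic on $X$, where $X=\mathbf H$ or $X=\mathbf H/2\pi\mathbb Z$, and $d\mu_\alpha=y^{\beta-2}dA$ with $z=x+iy$.

Put $w=f'/f$ and $\theta=\arg f$. Besides $\rho$, we consider a positive measure $Q$ and a complex measure $J$ on $\mathbf T_\ell$. The measures $\rho$, $J$, $Q$ are the images under $\theta$ of
\begin{equation}\label{meas}|f|^py^{\beta-2}dA,\qquad|f|^pw\,y^{\beta-1}dA,\qquad|f|^p|w|^2y^\beta dA,\end{equation}
respectively. We first show that $J$ and $Q$ are finite, and that $Q$ determines both $\rho$ and $J$. The Cauchy--Schwarz inequality between the three measures then becomes a differential inequality for $Q$.

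\subsection{Two identities}
Let $k\in C^\infty(\mathbf T_\ell)$ and $K=|f|^pk(\theta)$. Write $\bar\partial=\frac12(\partial_x+i\partial_y)$. Away from the zeros of $f$ we have $\bar\partial\log|f|=\bar w/2$ and $\bar\partial\theta=i\bar w/2$. Hence
\begin{equation}\label{loc}
\Delta K=|f|^p|w|^2\,\mathcal Lk(\theta),\qquad\bar\partial(Kw)=\frac12|f|^p|w|^2\big(pk(\theta)+ik'(\theta)\big).
\end{equation}
At distance $r$ from a zero of order $j$ we have $K=O(r^{jp})$ and $|\nabla K|+|Kw|=O(r^{jp-1})$, while the right sides of \eqref{loc} are $O(r^{jp-2})$. So the right sides are locally integrable, and the boundary terms on small circles around the zeros tend to $0$. Thus \eqref{loc} holds on all of $X$ in the sense of distributions.

Take $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Put
$$\chi_n(z)=\chi(x/n)\,\chi(y/n)\,(1-\chi(ny)),$$
omitting the first factor when $X$ is the cylinder. Then $\chi_n\in C_c^\infty(X)$, and $\chi_n=1$ on any given compact set for large $n$. Moreover $y|\nabla\chi_n|+y^2|\Delta\chi_n|$ is bounded uniformly in $n$. Therefore
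\begin{equation}\label{cut}|\nabla(y^\beta\chi_n)|\le c_0\,y^{\beta-1},\qquad|\Delta(y^\beta\chi_n)|\le c_0\,y^{\beta-2},\end{equation}
with $c_0$ independent of $n$. The first formula in \eqref{loc}, with $k=1$, gives
$$p^2\int_X|f|^p|w|^2y^\beta\chi_n\,dA=\int_X|f|^p\Delta(y^\beta\chi_n)\,dA\le c_0\|f\|^p_{p,\alpha}.$$
By Fatou's lemma the third measure in \eqref{meas} is finite. By the Cauchy--Schwarz inequality the second has finite total variation.

Now test both formulas \eqref{loc} against $y^\beta\chi_n$ and let $n\to\infty$. Dominated convergence applies because of \eqref{cut}. Since $\Delta y^\beta=\beta(\beta-1)y^{\beta-2}$ and $\bar\partial y^\beta=\frac i2\beta y^{\beta-1}$, we get
$$\int\mathcal Lk\,dQ=\beta(\beta-1)\int k\,d\rho,\qquad\int(pk+ik')\,dQ=-i\beta\int k\,dJ.$$
In other words, as distributions on $\mathbf T_\ell$,
\begin{equation}\label{ode}Q''+p^2Q=\beta(\beta-1)\rho,\qquad pQ-iQ'=-i\beta J.\end{equation}

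\subsection{The differential inequality}
By the first equation in \eqref{ode}, $Q''$ is a finite measure. So $Q$ has a nonnegative Lipschitz density, which we also call $Q$, and $Q'$ has bounded variation. By the second equation, $J$ has a bounded density. Define
$$q=Q^{1/\beta}.$$
Then \eqref{k1} holds.

For every arc $I\subset\mathbf T_\ell$, the Cauchy--Schwarz inequality on the set $\{\theta\in I\}\subset X$ gives
$$|J(I)|^2\le Q(I)\,\rho(I).$$
Divide by $|I|^2$ and shrink $I$ to its center. Let $\rho_0$ be the density of the absolutely continuous part of $\rho$. By Lebesgue's differentiation theorem and the second equation in \eqref{ode},
\begin{equation}\label{cs}p^2Q^2+(Q')^2\le\beta^2Q\rho_0\quad\text{a.e.}\end{equation}
In particular $\rho_0\ge\kappa^2Q$ a.e., which proves \eqref{k2}.

For $\eta>0$ put $Q_\eta=Q+\eta$ and $q_\eta=Q_\eta^{1/\beta}$. Since $\beta^2\rho_0-p^2Q\ge0$, inequality \eqref{cs} implies
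$$\frac{(Q')^2}{Q_\eta}\le\beta^2\rho_0-p^2Q\quad\text{a.e.}$$
The derivative $q_\eta'=\beta^{-1}Q_\eta^{1/\beta-1}Q'$ is the product of a Lipschitz function and a function of bounded variation, so the product rule applies to it. Using \eqref{ode} and $d\rho\ge\rho_0\,d\theta$, we obtain, in the sense of measures,
\begin{align*}
\beta Q_\eta^{1-1/\beta}\big(q_\eta''+\kappa^2q_\eta\big)
&=Q''-\frac{\beta-1}\beta\,\frac{(Q')^2}{Q_\eta}+\frac{p^2}\beta Q_\eta\\
&\ge\beta(\beta-1)\rho_0-p^2Q-\frac{\beta-1}\beta\big(\beta^2\rho_0-p^2Q\big)+\frac{p^2}\beta Q\\
&=0 .
\end{align*}
Thus $q_\eta''+\kappa^2q_\eta\ge0$. As $\eta\to0$, the functions $q_\eta$ converge uniformly to $q$. Hence $q$ is $\kappa$-trigonometrically convex, and the lemma is proved. \qed

\begin{thebibliography}{99}

\bibitem{dgz}
\textsc{Y. Ding, L. Grafakos, K. Zhu,} \emph{On the norm of the operator $aI+bH$ on $L^p(\mathbb R)$.} arXiv:1702.04848.

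\bibitem{essen}
\textsc{M. Ess\'en,} \emph{A superharmonic proof of the M. Riesz conjugate function theorem.} Ark. Mat. 22 (1984), 241--249.

\bibitem{ess}
\textsc{M. Ess\'en, D. F. Shea, C. S. Stanton,} \emph{A value-distribution criterion for the class $L\log L$, and some related questions.} Ann. Inst. Fourier 35 (1985), no. 4, 127--150.

\bibitem{ham}
\textsc{R. S. Hamilton,} \emph{Extremal quasiconformal mappings with prescribed boundary values.} Trans. Amer. Math. Soc. 138 (1969), 399--406.

\bibitem{studia}
\textsc{B. Hollenbeck, N. J. Kalton, I. E. Verbitsky,} \emph{Best constants for some operators associated with the Fourier and Hilbert transforms.} Studia Math. 157 (2003), 237--278.

\bibitem{verb1}
\textsc{B. Hollenbeck, I. E. Verbitsky,} \emph{Best constants for the Riesz projection.} J. Funct. Anal. 175 (2000), 370--392.

\bibitem{tams}
\textsc{D. Kalaj,} \emph{On Riesz type inequalities for harmonic mappings on the unit disk.} Trans. Amer. Math. Soc. 372 (2019), 4031--4051.

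\bibitem{kalaj}
\textsc{D. Kalaj,} \emph{On M. Riesz conjugate function theorem for harmonic functions.} Potential Anal. (2025); arXiv preprint, October 2023.

\bibitem{kg}
\textsc{D. Kalaj, A. Gjokaj,} \emph{Sharp weighted Riesz inequalities for harmonic mappings in the range $1<p<2$.} arXiv:2611.13285.

\bibitem{levin}
\textsc{B. Ya. Levin,} \emph{Lectures on entire functions.} Transl. Math. Monogr. 150, Amer. Math. Soc., Providence, RI, 1996.

\bibitem{ms}
\textsc{D. E. Marshall, W. Smith,} \emph{The angular distribution of mass by Bergman functions.} Rev. Mat. Iberoamericana 15 (1999), 93--116.

\bibitem{mel}
\textsc{P. Melentijevi\'c,} \emph{Hollenbeck--Verbitsky conjecture on best constant inequalities for analytic and co-analytic projections.} Math. Ann. (2024); arXiv:2203.14364.

\bibitem{melmar}
\textsc{P. Melentijevi\'c, M. Markovi\'c,} \emph{Best constants in inequalities involving analytic and co-analytic projections and Riesz's theorem in various function spaces.} Potential Anal. (2023); arXiv:1912.08944.

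\bibitem{os}
\textsc{M. Ortel, W. Smith,} \emph{The argument of an extremal dilatation.} Proc. Amer. Math. Soc. 104 (1988), 498--502.

\bibitem{pr}
\textsc{F. P\'erez-Gonz\'alez, J. C. Ramos Fern\'andez,} \emph{The angular distribution of mass by weighted Bergman functions.} Divulg. Mat. 12 (2004).

\bibitem{pik}
\textsc{S. K. Pichorides,} \emph{On the best values of the constants in the theorems of M. Riesz, Zygmund and Kolmogorov.} Studia Math. 44 (1972), 165--179.

\bibitem{shapiro}
\textsc{J. H. Shapiro,} \emph{The essential norm of a composition operator.} Ann. of Math. 125 (1987), 375--404.

\bibitem{ver}
\textsc{I. E. Verbitsky,} \emph{Estimate of the norm of a function in a Hardy space in terms of the norms of its real and imaginary parts.} Mat. Issled. 54 (1980), 16--20; English transl., Amer. Math. Soc. Transl. (2) 124 (1984), 11--15.

\end{thebibliography}
\end{document}
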